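\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumitem}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\MR}{\mathcal{R}}
\newcommand{\dos}{\mathsf{n}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{On Mott's law for the ac-conductivity of the Anderson model on the line and on strips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
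\maketitle

\begin{abstract}
Let \(H\) be the Anderson Hamiltonian on \(\Z\times\{1,\ldots,W\}\), \(W\geq 1\), with a bounded, compactly supported, piecewise H\"older single-site density. At every disorder strength and every Fermi energy, we prove that the averaged zero-temperature conductivity at frequency \(\nu\) satisfies
\[\lim_{\nu\downarrow0}\frac{\overline\sigma(\nu)}{\nu^2\log^2(1/\nu)}=\frac{\pi\dos^2}{6\gamma^3},\]
where \(\dos\) is the density of states and \(\gamma\) is the smallest positive Lyapunov exponent. This is the one-dimensional case of Mott's law. The best earlier result known to us is the upper bound \(O(\nu^2\log^3(1/\nu))\) of Klein, Lenoble, and M\"uller. We further show that \(\overline\sigma(\nu)/\nu^2\) is a polynomial in \(\log(1/\nu)\) up to a power-saving error. The proof expresses the conductivity through negative moments of coefficients of random matrix products, which we control by the method that Rush used for the superadditive pressure.
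\end{abstract}

\section{Introduction}
A disordered medium with localised states carries no direct current at zero temperature, but it does absorb energy from an alternating field. Mott \cite{Mot70} attributed the absorption at a low frequency \(\nu\) to resonant pairs of distant potential wells. He predicted that the conductivity in dimension \(d\) is of order \(\nu^2\log^{d+1}(1/\nu)\). Berezinskii \cite{Ber73} derived this law for a weakly disordered line by summing diagrams, and the two-well picture has since been developed in \cite{KLP03,ISOI12,FFG17}, among other places. These arguments are not rigorous. The purpose of this paper is to prove the law on the line and on strips.

Fix \(W\geq1\) and let \(\St=\Z\times\{1,\ldots,W\}\), with its nearest-neighbour graph structure. We write \(x_a\) for the first coordinate of \(a\in\St\), put \(x_{ab}=|x_a-x_b|\), and call \(\{a:x_a=x\}\) the \textit{layer} \(x\). The Anderson Hamiltonian on \(\ell^2(\St)\) is
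\[(H\psi)(a)=\sum_{b\sim a}\psi(b)+v_a\psi(a),\]
where the \(v_a\) are independent with a common density \(\varrho\). Throughout, \(\varrho\) is bounded and compactly supported, and there is a finite set \(\mathcal J\) such that \(\varrho\) is uniformly H\"older continuous on each component of \(\R\setminus\mathcal J\). The uniform density on any interval is an example.

Let \(X\) be multiplication by \(x_a\), and let \(\dot X=i[H,X]\), which is a bounded operator. The \textit{velocity correlation measure} is the finite measure on \(\R^2\) given by
\[\Phi(A\times B)=\E\sum_{x_a=0}\|1_B(H)\dot X1_A(H)\delta_a\|^2.\]
Equivalently, \(\Phi\) is the joint spectral measure of \(\dot X\) for right and left multiplication by \(H\), on the Hilbert space of covariant operators with the trace per unit length. For a Fermi energy \(E_F\), the \textit{averaged in-phase conductivity} is
\begin{equation}\label{eqn:sigma}
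\overline\sigma(\nu)=\frac{\pi}{\nu}\int_{\{E\leq E_F<E'\leq E+\nu\}}\frac{\diff\Phi(E,E')}{E'-E}.
\end{equation}
This is the mean over \([0,\nu]\) of the conductivity measure which Klein, Lenoble, and M\"uller obtained from linear response theory \cite{KLM07}; see also \cite{KM08}.

The main theorem of \cite{KLM07} says that on \(\Z^d\), when \(E_F\) is in the region of complete localisation,
\[\overline\sigma(\nu)\leq C\nu^2\log^{d+2}(1/\nu)\]
for small \(\nu\). This has one more logarithm than Mott's prediction. To our knowledge, neither the removal of this logarithm nor a matching lower bound has been achieved for the Anderson model in any dimension.

\subsection{Statement of main theorems}
Let \(\gamma>0\) be the smallest positive Lyapunov exponent of the transfer matrices at energy \(E_F\). The density of states per unit length at \(E_F\) is
\[\dos=\lim_{y\downarrow0}\frac1\pi\sum_{x_a=0}\E\im\langle\delta_a,(H-E_F-iy)^{-1}\delta_a\rangle.\]
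The limit exists for every \(E_F\) by Lemma \ref{lem:selfenergy}. It is positive for almost every \(E_F\) with respect to the density of states measure.

\begin{theo}\label{theo:mott}
For every \(W\geq1\) and \(E_F\in\R\) there exist \(\varepsilon_0>0\) and a real polynomial
\[q(u)=\frac{\dos^2}{2\gamma^3}u^2+q_1u+q_0\]
such that, as \(\nu\downarrow0\),
\[\overline\sigma(\nu)=\frac\pi\nu\int_0^\nu\omega^2q\Big(\log\frac1\omega\Big)\diff\omega+O(\nu^{2+\varepsilon_0}).\]
In particular, \(\overline\sigma(\nu)/(\nu^2\log^2(1/\nu))\rightarrow\pi\dos^2/(6\gamma^3)\).
\end{theo}

We make no claim about dimensions \(d\geq2\) or about singular single-site distributions.

Our second theorem produces the polynomial \(q\). Almost surely there is a unique \(g_a\in\ell^2(\St)\) with \((H-E_F)g_a=\delta_a\) (see Section \ref{subsec:consequences}). We set
\begin{equation}\label{eqn:wells}
m_a=v_a-\frac1{g_a(a)},\qquad d_a=\frac{\langle g_a,Xg_a\rangle}{\|g_a\|^2},\qquad t_{ab}=\frac{|g_a(b)|}{\|g_a\|\|g_b\|}.
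\end{equation}
Changing \(v_a\) to \(m_a\) creates an eigenfunction of energy \(E_F\), with centre of mass \(d_a\). The number \(t_{ab}\) plays the role of the tunnelling amplitude between two such wells. Define
\[\MR(z)=\sum_{x_a=0}\ \sum_{x_b\geq1}\E\big[\varrho(m_a)\varrho(m_b)(d_a-d_b)^2\,t_{ab}^{\,z}\big].\]

\begin{theo}\label{theo:pole}
There exists \(s_0>0\) such that \(\MR(z)\) converges absolutely for \(0<\re z\leq s_0\) and extends meromorphically to a neighbourhood of the strip \(|\re z|\leq s_0\). It is \(O(|z|^2)\) at infinity in the strip, it has no pole there except possibly at \(0\), and \(z^3\MR(z)\rightarrow2\dos^2/\gamma^3\) as \(z\rightarrow0\).
\end{theo}

We will show that Theorem \ref{theo:mott} holds with
\begin{equation}\label{eqn:q}
q(u)=\operatorname*{Res}_{z=0}\ e^{uz}\widehat\varphi(z)\MR(z),\qquad\text{where}\quad\widehat\varphi(z)=2^{z-1}\int_0^{\pi/2}(\sin\theta)^{1-z}\diff\theta.
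\end{equation}

\subsection{Key ideas}
Tunnelling amplitudes are small because transfer matrices are large. For \(W=1\), the Green function \(g_a(b)\) is the reciprocal of a coefficient of a transfer matrix. For general \(W\) it is a ratio of two coefficients, taken in different exterior powers. So \(\MR(z)\) involves negative powers of matrix coefficients, and when \(W>1\) it does so on both sides of the imaginary axis.

Negative powers are the difficulty that Rush faced in \cite{Rus23}. His key observation \cite[Lemmas 6.2 and 6.5]{Rus23} is that the projective transfer operator at a parameter \(t<0\) still governs such quantities, provided that the law of the direction has dimension greater than \(-t\). Here dimension refers to the mass of neighbourhoods of hyperplanes. The condition makes the singular angular factor integrable, and Rush used it to continue the pressure analytically through \(0\). We apply the same idea on a space of isotropic flags. It gives the moments of the Green function in terms of the leading eigenvalue of the operator, and it lets us continue \(\MR\) through \(0\). The triple pole there is the source of Mott's two logarithms. The operators go back to Le Page \cite{LeP82} and the regularity near hyperplanes to Guivarc'h \cite{Gui90}. The dimension bound is easier for us than in \cite{Rus23}, because \(\varrho\) is a density.

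It remains to make Mott's picture rigorous. As in \cite{KLM07}, we pass to a finite box and use Minami's estimate. That estimate alone allows each of about \(\log(1/\nu)\) separations to contribute \(\nu^2\log^2(1/\nu)\), which accounts for the extra logarithm. Instead, we distribute each pair of eigenfunctions over pairs of sites \(\{a,b\}\), with weight \(|\psi_i\wedge\psi_j(a,b)|^2\). For a typical potential off \(\{a,b\}\), the problem reduces to a \(2\times2\) matrix and the integral over \(v_a,v_b\) can be computed. Minami's estimate is needed only for atypical potentials. Since it involves only the variables \(v_a,v_b\), its bound is then multiplied by the small probability of such a potential.

\subsection{Organisation}
Section \ref{sec:prelim} collects the results that we quote and studies the transfer operator. In Section \ref{sec:moments} we prove the dimension bound and deduce the moment estimates. Theorem \ref{theo:pole} is proved in Section \ref{sec:pole}. Section \ref{sec:pairs} contains the analysis of resonant pairs, and we prove Theorem \ref{theo:mott} in Section \ref{sec:mott}.

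\section{Preliminaries}\label{sec:prelim}
By translating \(\varrho\) we may assume that \(E_F=0\). The letters \(c,C\) denote positive constants which depend only on \(W\) and \(\varrho\) and may change from line to line. A \textit{box} is a union of consecutive layers, finite or infinite, and distances are measured in the first coordinate. We write \(H_\Lambda\) for the restriction of \(H\) to \(\Lambda\). For finite \(\Lambda\) it is almost surely invertible, and we put \(G_\Lambda=H_\Lambda^{-1}\) and \(g_a^\Lambda=G_\Lambda\delta_a\). As \(H_\Lambda g_a^\Lambda=\delta_a\), we always have \(\|g_a^\Lambda\|\geq c\).

\subsection{Spectral averaging}
Parts (i) to (iv) of the next theorem are from \cite{AM93}, \cite{Weg81}, \cite{Min96} (see also \cite{GV07}), and \cite{Aiz94} (see also \cite[Chapter 7]{AW15}), respectively.

\begin{theo}\label{theo:averaging}
Let \(\Lambda\subset\St\) be finite, \(a,b\in\Lambda\), and \(0<s<1\).
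\begin{enumerate}[label=(\roman*)]
\item \(\E|(H_\Lambda-E)^{-1}(a,b)|^s\leq C_s\) for all \(E\in\R\).
\item \(\PP(\|G_\Lambda\|>r)\leq C|\Lambda|/r\) for all \(r>0\).
\item Let \(a\neq b\) and \(\im\zeta>0\), and fix the potential off \(\{a,b\}\). Then the average over \(v_a,v_b\) of \(\det\big(\im(H_\Lambda-\zeta)^{-1}|_{\{a,b\}}\big)\) is at most \(\pi^2\|\varrho\|_\infty^2\).
\item If \(I\) is a fixed bounded open interval containing \([-\|H\|,\|H\|]\) almost surely, then
\[\E\sup_{t\in\R}|\langle\delta_b,e^{itH_\Lambda}\delta_a\rangle|\leq C_s\Big(\int_I\E|(H_\Lambda-E)^{-1}(a,b)|^s\diff E\Big)^{1/(2-s)}.\]
\end{enumerate}
\end{theo}

\subsection{The cocycle on isotropic flags}
Let \(V_x\) be the restriction of \(H\) to layer \(x\). The transfer matrices
\[T_x=\begin{pmatrix}-V_x&-1\\1&0\end{pmatrix}\in\mathrm{Sp}_{2W}(\R)\]
are independent, identically distributed, and bounded. Put \(T_{[x,y]}=T_y\cdots T_x\) and \(T^{(n)}=T_{[1,n]}\).

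Let \(\Fl\) be the space of flags \(\xi=(\xi_{W-1}\subset\xi_W)\), where \(\xi_W\subset\R^{2W}\) is Lagrangian and \(\xi_{W-1}\) is a hyperplane in \(\xi_W\). We identify \(\xi_k\) with a unit vector of \(\wedge^k\R^{2W}\), up to sign, and define
\[\beta(g,\xi)=\log|(\wedge^Wg)\xi_W|-\log|(\wedge^{W-1}g)\xi_{W-1}|,\qquad\vartheta_k(\xi,\xi')=|\langle\xi_k,\xi_k'\rangle|.\]
Then \(\beta(gh,\xi)=\beta(g,h\xi)+\beta(h,\xi)\). The connected compact group \(K=\mathrm{Sp}_{2W}(\R)\cap\mathrm O_{2W}(\R)\) acts transitively on \(\Fl\), and \(\diff\xi\) denotes the \(K\)-invariant probability measure. For \(W=1\), the space \(\Fl\) is the projective line and \(\beta\) is the usual norm cocycle.

Part (i) below is \cite[Lemma 2.3]{GS22}. Part (ii) follows from the Zariski density proved in \cite{GM89} and the theory of \cite{GR85}; see \cite[Chapters 10 and 13]{BQ16}.

\begin{theo}\label{theo:cocycle}
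\begin{enumerate}[label=(\roman*)]
\item There exists \(n_0\) such that \(T^{(n_0)}\) has a bounded density with respect to Haar measure. This holds at every energy, with a locally uniform bound.
\item There is a probability measure \(\eta\) on \(\Fl\) such that \(\E f(T^{(n)}\xi)\rightarrow\int f\diff\eta\) uniformly in \(\xi\) for every continuous \(f\). Moreover, \(\int\E\beta(T_0,\xi)\diff\eta(\xi)=\gamma>0\).
\end{enumerate}
\end{theo}

\begin{lemma}\label{lem:density}
The pair \((T^{(n_0)}\xi,\beta(T^{(n_0)},\xi))\) has a density \(p_\xi\) on \(\Fl\times\R\). These densities are uniformly bounded and supported in a fixed compact set, and \(\xi\mapsto p_\xi\) is continuous into \(L^1\).
\end{lemma}

\begin{proof}
The action \(g(\xi,u)=(g\xi,u+\beta(g,\xi))\) on \(\Fl\times\R\) is transitive. Indeed, \(K\) is transitive on \(\Fl\), while the diagonal matrices fix the standard flag \(\xi^0\) and translate \(u\) by an arbitrary amount. So \(g\mapsto g(\xi^0,0)\) is a submersion, and it sends bounded, compactly supported densities to densities of the same kind. If \(\xi=k\xi^0\) with \(k\in K\), then \(p_\xi\) is the image of the law of \(T^{(n_0)}k\). The lemma now follows from Theorem \ref{theo:cocycle}(i) and the continuity of translations in \(L^1\).
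\end{proof}

\subsection{The transfer operator \(\Lo_z\)}
On the bounded Borel functions on \(\Fl\), with the supremum norm, define
\[\Lo_zf(\xi)=\E\big[e^{-z\beta(T_0,\xi)}f(T_0\xi)\big],\qquad Pf=\Big(\int f\diff\eta\Big)1.\]
The map \(z\mapsto\Lo_z\) is entire. Note that \(z>0\) corresponds to the negative parameter \(t=-z\) of \cite{Rus23}.

\begin{prop}\label{prop:operator}
There exist \(s_1>0\) and a function \(\kappa\), analytic near \([-s_1,s_1]\) and positive on it, with \(\kappa(0)=1\) and \(\kappa<1\) on \((0,s_1]\), such that:
\begin{enumerate}[label=(\roman*)]
\item \(\|\Lo_z^n\|\leq C\kappa(\re z)^n\) for \(|\re z|\leq s_1\);
\item \((1-\Lo_z)^{-1}\) is meromorphic for \(|\re z|<s_1\), has a simple pole at \(0\) with residue \(P/\gamma\), and is bounded outside any neighbourhood of \(0\).
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:density}, \(\Lo_0^{n_0}\) maps the unit ball to a precompact set of continuous functions. Hence Theorem \ref{theo:cocycle}(ii) gives \(\|\Lo_0^n-P\|\rightarrow0\). So \(1\) is a simple eigenvalue of \(\Lo_0\), and the rest of the spectrum lies in a smaller disc. By analytic perturbation theory, for \(z\) in some disc \(|z|\leq r\) the operator \(\Lo_z\) has a simple dominant eigenvalue \(\kappa(z)\), and \(\kappa'(0)=-\gamma\). Taking \(r\) small, this proves the assertions of (ii) in that disc. It also proves (i), since \(\|\Lo_z^n\|\leq\|\Lo_{\re z}^n\|\).

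For real \(y\) we have
\[\|\Lo_{iy}^{n_0}\|\leq\sup_{\xi}\int_{\Fl}\Big|\int_\R e^{-iyu}p_\xi(\xi',u)\diff u\Big|\diff\xi'.\]
The expression under the supremum is continuous in \((\xi,y)\) and is strictly less than \(1\) when \(y\neq0\). It tends to \(0\) as \(|y|\rightarrow\infty\), uniformly in \(\xi\), by the Riemann--Lebesgue lemma and the compactness of \(\{p_\xi\}\) in \(L^1\). Thus \(\sup_{|y|\geq r/2}\|\Lo_{iy}^{n_0}\|<1\). As \(\|\Lo_{s+iy}^{n_0}-\Lo_{iy}^{n_0}\|\leq C|s|\) for \(|s|\leq1\), the same inequality holds in a thin strip. This completes the proof of (ii).
\end{proof}

\section{Negative moments}\label{sec:moments}
\subsection{A dimension bound and the moments of the Green function}
The first lemma is our version of the dimension hypothesis in \cite[Lemma 6.2]{Rus23}.

\begin{lemma}\label{lem:dimension}
There exists \(\alpha>0\) such that \(\E\,\vartheta_k(T^{(n)}\xi,\xi')^{-\alpha}\leq C\) for all \(n\geq n_0\), all \(\xi,\xi'\in\Fl\), and \(k\in\{W-1,W\}\).
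\end{lemma}

\begin{proof}
Conditioning on the first \(n-n_0\) matrices, we see from Lemma \ref{lem:density} that \(T^{(n)}\xi\) has a uniformly bounded density. So it suffices to bound \(\int_K|\langle(\wedge^kg)\xi_k',\xi_k'\rangle|^{-\alpha}\diff g\). This integral does not depend on \(\xi'\), because \(K\) is transitive. The inner product is a real-analytic function on the compact connected group \(K\) and equals \(1\) at the identity. Therefore some negative power of its modulus is integrable.
\end{proof}

Let \(a=(0,i)\) and \(b=(x,j)\), \(x\geq0\), belong to a finite box \(\Lambda\). Let \(\Gamma_-\) be the block at layer \(-1\) of the Green function of the part of \(\Lambda\) to the left of layer \(0\). Let \(\Gamma_+\) be the block at layer \(x+1\) of the Green function of the part to the right of layer \(x\). If a part is empty, the corresponding matrix is \(0\). The columns of
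\[U_-=\begin{pmatrix}1\\-\Gamma_-\end{pmatrix},\qquad U_+=\begin{pmatrix}1\\ \Gamma_+\end{pmatrix}\]
span Lagrangian subspaces. Omitting column \(i\) of \(U_-\) and column \(j\) of \(U_+\) defines flags \(\xi_a^-\) and \(\xi_b^+\). Let \(1/w_a^-\) and \(1/w_b^+\) be the distances from the omitted columns to the spans of the remaining ones. Then
\begin{equation}\label{eqn:w}
(1+\|\Gamma_-\|)^{-1}\leq w_a^-\leq1,\qquad(1+\|\Gamma_+\|)^{-1}\leq w_b^+\leq1.
\end{equation}
The next lemma is a form of the standard transfer matrix expression for the Green function (compare \cite[Section 2.2]{MS22}).

\begin{lemma}\label{lem:ratio}
With \(\Theta=\vartheta_{W-1}/\vartheta_W\), almost surely
\[|G_\Lambda(a,b)|=w_a^-\,w_b^+\,e^{-\beta(T_{[0,x]},\xi_a^-)}\,\Theta(T_{[0,x]}\xi_a^-,\xi_b^+).\]
\end{lemma}

\begin{proof}
Let \(\psi(y)\) be the block of \(G_\Lambda\) between layers \(y\) and \(x\). Then \(\psi(-1)=-\Gamma_-\psi(0)\) and \(\psi(x+1)=-\Gamma_+\psi(x)\). The equation \(H_\Lambda G_\Lambda=1\) gives
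\[T_{[0,x]}U_-\psi(0)=\begin{pmatrix}\psi(x+1)-1\\ \psi(x)\end{pmatrix},\]
so \(U_+^\tp T_{[0,x]}U_-\psi(0)=-1\). By Cramer's rule, \(|G_\Lambda(a,b)|\) is the modulus of the ratio of the \((j,i)\) minor of \(U_+^\tp T_{[0,x]}U_-\) to its determinant. Writing both as inner products of wedge products of columns gives the formula.
\end{proof}

\begin{prop}\label{prop:moments}
There exists \(s_2\in(0,s_1]\) such that, for all \(|s|\leq s_2\), all finite boxes \(\Lambda\), and all \(a,b\in\Lambda\),
\[\E|G_\Lambda(a,b)|^s\leq C\kappa(s)^{x_{ab}}.\]
\end{prop}

\begin{proof}
We keep the notation above and first suppose that \(x\geq n_0\). Condition on the layers outside \([0,x]\). By Lemma \ref{lem:ratio}, the conditional expectation of \(|G_\Lambda(a,b)|^s\) is
\[(w_a^-w_b^+)^s\,(\Lo_s^{x+1-n_0}f)(\xi_a^-),\qquad\text{where}\quad f(\xi)=\E\big[e^{-s\beta(T^{(n_0)},\xi)}\Theta(T^{(n_0)}\xi,\xi_b^+)^s\big]\]
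and \(\xi_b^+\) is held fixed. If \(s>0\) then \(\Theta^s\leq\vartheta_W^{-s}\), and if \(s<0\) then \(\Theta^s\leq\vartheta_{W-1}^{-|s|}\). So \(\|f\|_\infty\leq C\) whenever \(|s|\) is less than the exponent \(\alpha\) of Lemma \ref{lem:dimension}. The bound follows from Proposition \ref{prop:operator}(i), (\ref{eqn:w}), and Theorem \ref{theo:averaging}(i).

Now let \(x<n_0\). For \(s\geq0\) we can use Theorem \ref{theo:averaging}(i). For \(s<0\), let \(\Lambda_0\) consist of the layers of \(\Lambda\) in \([-1,x+1]\). The restriction of \(G_\Lambda\) to \(\Lambda_0\) is \(D^{-1}\), where \(D\) is \(H_{\Lambda_0}\) with Green function blocks of \(\Lambda\setminus\Lambda_0\) subtracted on layers \(-1\) and \(x+1\). By Theorem \ref{theo:averaging}(i), a small positive moment of \(|\det D|\) is bounded.

Choose a shortest path \(\mathcal P\) from \(a\) to \(b\). It lies in the layers \([0,x]\). The \((a,b)\) cofactor of \(D\) is affine in each of the variables \(v_{a'}\), \(a'\in\Lambda_0\setminus\mathcal P\). The coefficient of the product of all these variables is, up to sign, the corner cofactor of the tridiagonal matrix \(H_{\mathcal P}\), which is \(\pm1\). We apply the inequality \(\E|Av+B|^{-1/2}\leq C|A|^{-1/2}\) once for each variable, and find that the cofactor has a bounded moment of order \(-1/2\). Cramer's rule and the Cauchy--Schwarz inequality finish the proof.
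\end{proof}

\subsection{Consequences}\label{subsec:consequences}
Write \(\|f\|_a=\|(1+|X-x_a|)f\|\).

\begin{lemma}\label{lem:local}
There exists \(s>0\) such that, for all finite boxes \(\Lambda\subset\Lambda'\) and \(a\in\Lambda\),
\[\E\|g_a^\Lambda\|_a^s\leq C,\qquad\E\|g_a^{\Lambda'}-g_a^\Lambda\|_a^s\leq Ce^{-c\dist(a,\Lambda'\setminus\Lambda)}.\]
\end{lemma}

\begin{proof}
The first bound follows from Proposition \ref{prop:moments}, as \(\kappa(s)<1\). For the second, note that \(g_a^{\Lambda'}-g_a^\Lambda=-\sum g_a^\Lambda(b)g_{b'}^{\Lambda'}\), where the sum is over the edges from \(b\in\Lambda\) to \(b'\in\Lambda'\setminus\Lambda\). Now halve \(s\) and apply the Cauchy--Schwarz inequality.
\end{proof}

For an infinite box \(\Lambda\), we may therefore define \(g_a^\Lambda\), and so \(G_\Lambda(a,b)\), as an almost sure limit along an exhaustion by finite boxes. Lemma \ref{lem:ratio}, Proposition \ref{prop:moments}, and Lemma \ref{lem:local} pass to the limit. We have \(H_\Lambda g_a^\Lambda=\delta_a\) for every \(a\), so \(H_\Lambda\) is injective and \(g_a^{\St}\) is the vector \(g_a\) of the introduction. We write \(G=G_{\St}\), and define \(m_a^\Lambda,d_a^\Lambda,t_{ab}^\Lambda\) by (\ref{eqn:wells}) with \(g^\Lambda\) in place of \(g\). Since \(\|g_a^\Lambda\|\geq c\), Proposition \ref{prop:moments} and Lemma \ref{lem:local} give, for all boxes and some \(s>0\),
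\begin{equation}\label{eqn:tails}
\PP(|d_a^\Lambda-x_a|>r)\leq Ce^{-cr},\qquad\E(t_{ab}^\Lambda)^s\leq Ce^{-cx_{ab}},\qquad\E(t_{ab}^\Lambda)^{-s}\leq Ce^{Cx_{ab}}.
\end{equation}

\begin{lemma}\label{lem:dynamical}
For every box \(\Lambda\) we have \(\E\sup_t|\langle\delta_b,e^{itH_\Lambda}\delta_a\rangle|\leq Ce^{-cx_{ab}}\).
\end{lemma}

\begin{proof}
The proof of Proposition \ref{prop:moments} for \(s>0\) applies at any energy. The bound in Lemma \ref{lem:dimension} is locally uniform in the energy, by Theorem \ref{theo:cocycle}(i). The norm \(\|\Lo_s^n\|=\sup_\xi\E e^{-s\beta(T^{(n)},\xi)}\) is continuous in the energy. So an inequality \(\|\Lo_s^n\|<1\) for one \(n\) persists at nearby energies, and gives uniform exponential decay there. By compactness and Jensen's inequality, there is a single \(s>0\) with \(\E|(H_\Lambda-E)^{-1}(a,b)|^s\leq Ce^{-cx_{ab}}\) for all \(E\in I\) and all finite boxes. Now apply Theorem \ref{theo:averaging}(iv). The case of infinite boxes follows by strong convergence and Fatou's lemma.
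\end{proof}

\begin{lemma}\label{lem:selfenergy}
We have \(\PP(\dist(m_a,\mathcal J)\leq r)\leq Cr^\alpha\) for all \(r>0\). Moreover, the limit defining \(\dos\) exists and equals \(\sum_{x_a=0}\E\varrho(m_a)\).
\end{lemma}

\begin{proof}
Let \(x_a=0\) and let \(\Lambda\) be a large finite box around \(a\). The number \(m_a^\Lambda\) does not depend on \(v_a\), and \(G_\Lambda(a,a)=1/(v_a-m_a^\Lambda)\). Lemma \ref{lem:ratio} with \(b=a\) gives
\[|v_a-m_a^\Lambda|\geq c\,\vartheta_W(\xi_a^-,T_0^\tp\xi_a^+).\]
This is an algebraic inequality, valid for all values of \(v_a\) in a fixed bounded set, so we may take \(v_a\in\mathcal J\). The Lagrangian of \(\xi_a^-\) is the image under \(T_{[-n_0,-1]}\) of a Lagrangian determined by the layers further to the left. Lemma \ref{lem:dimension} thus gives \(\E\dist(m_a^\Lambda,\mathcal J)^{-\alpha}\leq C\), and the first claim follows by Fatou's lemma.

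For \(y>0\), write \(\langle\delta_a,(H-iy)^{-1}\delta_a\rangle=1/(v_a-m(y))\). Then \(\im m(y)>0\) and \(m(y)\) does not depend on \(v_a\). As \(y\downarrow0\) we have \((H-iy)^{-1}Hg_a\rightarrow g_a\), so \(m(y)\rightarrow m_a\). The average of \(\pi^{-1}\im(v_a-m(y))^{-1}\) over \(v_a\) is the Poisson integral of \(\varrho\) at \(m(y)\). It is bounded, and it tends to \(\varrho(m_a)\) because almost surely \(m_a\notin\mathcal J\).
\end{proof}

\section{Proof of Theorem \ref{theo:pole}}\label{sec:pole}
For \(j\in\{0,1,2\}\), consider the random variable
\[A_{a,j}(z)=\varrho(m_a)(d_a-x_a)^j\|g_a\|^{-z}.\]

\begin{lemma}\label{lem:ends}
There exists \(s_3>0\) such that the following holds for \(|\re z|\leq s_3\) and \(k\geq0\). We have \(\|A_{a,j}(z)\|_{L^4}\leq C\). The conditional expectation of \(A_{a,j}(z)\) given the layers \(\leq x_a+k\) is within \(C(1+|z|)e^{-ck}\) of \(A_{a,j}(z)\) in \(L^4\). The same is true for the layers \(\geq x_a-k\).
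\end{lemma}

\begin{proof}
Let \(\Lambda\) be the half-infinite box in question, and let \(A'\) be defined like \(A=A_{a,j}(z)\) but using \(g_a^\Lambda\). If \(s_3\) is small, then \(A\) and \(A'\) are bounded in \(L^8\), by Lemma \ref{lem:local} and (\ref{eqn:tails}). It suffices to bound \(\|A-A'\|_{L^4}\).

By Lemma \ref{lem:local} there is \(c_1>0\) such that \(\|g_a-g_a^\Lambda\|_a\leq e^{-c_1k}\) outside an event of probability \(Ce^{-ck}\). Let \(c_2\) be a small multiple of \(c_1\). By Proposition \ref{prop:moments} and Lemmas \ref{lem:local} and \ref{lem:selfenergy}, outside a further event of probability \(Ce^{-ck}\) we have
\[\|g_a\|_a\leq e^{c_2k},\qquad|g_a(a)|\geq e^{-c_2k},\qquad\dist(m_a,\mathcal J)\geq e^{-c_2k}.\]
When all these inequalities hold, the H\"older continuity of \(\varrho\) off \(\mathcal J\) gives \(|A-A'|\leq C(1+|z|)e^{-ck}\). On the exceptional events we use the \(L^8\) bound.
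\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:pole}]
Let \(a=(0,i)\) and \(b=(x,i')\). Expanding the square of \(d_b-d_a=x+(d_b-x_b)-(d_a-x_a)\), we see that \(\MR(z)\) is a finite linear combination of series
\begin{equation}\label{eqn:series}
\sum_{x\geq1}x^p\,\E\big[A\,|G(a,b)|^z\,B\big],\qquad A=A_{a,j}(z),\quad B=A_{b,j'}(z),\quad p+j+j'=2.
\end{equation}
Write \(A=\sum_{k\geq0}A_k\), where \(A_0+\cdots+A_k\) is the conditional expectation of \(A\) given the layers \(\leq k\). Similarly write \(B=\sum_{l\geq0}B_l\), using the layers \(\geq x-l\). These terms are analytic in \(z\), and by Lemma \ref{lem:ends}
\[\|A_k\|_{L^4}\leq C(1+|z|)e^{-ck},\qquad\|B_l\|_{L^4}\leq C(1+|z|)e^{-cl}.\]
We work in the strip \(|\re z|\leq2s_0\), where \(s_0\) is small compared with these exponents and with \(\alpha\), \(s_2\), and \(s_3\).

First consider the terms with \(x\leq k+l+n_0\). By H\"older's inequality and Proposition \ref{prop:moments},
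\[\big|\E[A_k|G(a,b)|^zB_l]\big|\leq C(1+|z|)^2e^{-c(k+l)+Cs_0x}.\]
So these terms contribute to (\ref{eqn:series}) an analytic function of size \(O((1+|z|)^2)\).

Now let \(x=r+k+l+n_0+1\) with \(r\geq0\). We split the layers at \(k\) and at \(k+r\). By Lemma \ref{lem:ratio}, the cocycle relation, and independence,
\[\E[A_k|G(a,b)|^zB_l]=\lambda_k(\Lo_z^rf_l),\]
where, writing \(T=T_{[x-l-n_0,x]}\),
\begin{align*}
\lambda_k(f)&=\E\big[A_k\,(w_a^-)^z\,e^{-z\beta(T_{[0,k]},\xi_a^-)}f(T_{[0,k]}\xi_a^-)\big],\\
f_l(\xi)&=\E\big[B_l\,(w_b^+)^z\,e^{-z\beta(T,\xi)}\,\Theta(T\xi,\xi_b^+)^z\big].
\end{align*}
Neither \(\lambda_k\) nor \(f_l\) depends on \(x\). The flag \(\xi_b^+\) is independent of \(T\), so Lemma \ref{lem:dimension} bounds the singular factor \(\Theta(T\xi,\xi_b^+)^z\) in \(L^4\), uniformly in \(\xi\) and \(l\). Since \(\beta(T_0,\cdot)\) is bounded, H\"older's inequality and (\ref{eqn:w}) give
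\[\|\lambda_k\|\leq C(1+|z|)e^{-ck+Cs_0k},\qquad\|f_l\|_\infty\leq C(1+|z|)e^{-cl+Cs_0l}.\]
Together with Proposition \ref{prop:operator}(i), this proves absolute convergence for \(\re z>0\).

For such \(z\) and any \(h\geq1\), the sum \(\sum_{r\geq0}(r+h)^p\Lo_z^r\) is a linear combination of \((1-\Lo_z)^{-1},\ldots,(1-\Lo_z)^{-p-1}\). The coefficients are \(O(h^2)\), and the last one is \(p!\). We take \(h=k+l+n_0+1\) and sum over \(k\) and \(l\). Proposition \ref{prop:operator}(ii) then continues (\ref{eqn:series}) to the whole strip, with the required growth and with a pole of order at most \(p+1\) at \(0\).

Only \(p=2\) contributes to the term of order \(z^{-3}\). At \(z=0\) we have \(f_l\equiv\E B_l\) and \(\lambda_k(1)=\E A_k\). So the coefficient of \(z^{-3}\) in (\ref{eqn:series}) is
\[\frac2{\gamma^3}\sum_{k,l}\lambda_k(Pf_l)=\frac2{\gamma^3}\,\E\varrho(m_a)\,\E\varrho(m_b).\]
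Summing over \(i\) and \(i'\) and using Lemma \ref{lem:selfenergy} gives \(2\dos^2/\gamma^3\).
\end{proof}

\section{Analysis of resonant pairs}\label{sec:pairs}
Let \(\varepsilon>0\) and, for small \(\nu\), put
\[L=2\lceil\nu^{-\varepsilon}\rceil,\qquad R=\lceil\log^2(1/\nu)\rceil.\]
From now on implied constants may depend on \(\varepsilon\), but exponents denoted by \(c,C\) do not. We write \(\err\) for any quantity which is \(O(L^C\nu^c)\), and call an event \textit{rare} if its probability is \(\err\). Only finitely many such exponents will occur. We fix \(\varepsilon\) small enough in terms of them, and in particular so that every \(\err\) is \(O(L^{-20})\).

Write \(\omega=E'-E\). We call a smooth real function \(F(E,E')\) \textit{admissible} if it is supported in
\[\{|E|\leq2\nu,\ |E'|\leq2\nu,\ \omega\geq\nu/4\}\]
and its derivatives of order \(k\) are \(O((L/\nu)^k)\) for \(0\leq k\leq4\).

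For \(t\in\R\), let \(\lambda_-\leq\lambda_+\) be the eigenvalues of \(\left(\begin{smallmatrix}\lambda&t\\t&\lambda'\end{smallmatrix}\right)\), and define
\[I_F(t)=\iint F(\lambda_-,\lambda_+)^2\frac{t^2}{(\lambda_+-\lambda_-)^2}\diff\lambda\diff\lambda'.\]
This function is even, vanishes for \(|t|>2\nu\), and is \(O(\min\{\nu^2,t^2\})\). Its Lipschitz constant is \(O(L\nu)\). By (\ref{eqn:tails}) and the Cauchy--Schwarz inequality, for every box and \(x=x_{ab}\),
\begin{equation}\label{eqn:rough}
\E\big[(d_a^\Lambda-d_b^\Lambda)^2I_F(t_{ab}^\Lambda)\big]=O\big(\nu^2(1+x)^2\min\{1,\ \nu^{-1}e^{-cx},\ \nu^ce^{Cx}\}\big).
\end{equation}
Finally, put
\[Y_{ab}=\varrho(m_a)\varrho(m_b)(d_a-d_b)^2I_F(t_{ab}).\]
The aim of this section is to prove the following.

\begin{prop}\label{prop:pairs}
For admissible \(F\),
\[\int F^2\omega^{-2}\diff\Phi=\sum_{x_a=0}\ \sum_{x_b\geq1}\E Y_{ab}+O(\nu^2R^4/L).\]
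\end{prop}

\subsection{Passing to a finite box}
Let \(\Lambda_L\) be the box with layers \(1,\ldots,L\). For a finite box \(\Lambda\), let \((E_i,\psi_i)\) be a real orthonormal system of eigenpairs of \(H_\Lambda\), and define
\[S(\Lambda)=\sum_{i,j}F(E_i,E_j)^2\langle\psi_i,X\psi_j\rangle^2.\]

\begin{lemma}\label{lem:finite}
\(\displaystyle L\int F^2\omega^{-2}\diff\Phi=\E S(\Lambda_{2L})-\E S(\Lambda_L)+O(\nu^3)\).
\end{lemma}

\begin{proof}
Write \(F/\omega=\iint f(s,s')e^{i(sE+s'E')}\diff s\diff s'\). Then \(\iint|f|(1+|s|+|s'|)=O(\nu^{-C})\). For any box put
\[Z_\Lambda=\iint f(s,s')\,e^{is'H_\Lambda}\,i[H_\Lambda,X]\,e^{isH_\Lambda}\diff s\diff s',\]
so that \(\|Z_\Lambda\|=O(\nu^{-C})\). If \(\Lambda\) is finite, then \(\sum_{a\in\Lambda}\|Z_\Lambda\delta_a\|^2=S(\Lambda)\). On the whole strip, \(\E\sum_{x_a=0}\|Z_{\St}\delta_a\|^2=\int F^2\omega^{-2}\diff\Phi\).

Suppose that \(\Lambda\subset\Lambda'\) and \(\dist(a,\Lambda'\setminus\Lambda)\geq L/2\). By Duhamel's formula and Lemma \ref{lem:dynamical},
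\[\E\|(e^{isH_{\Lambda'}}-e^{isH_\Lambda})\delta_b\|\leq C|s|e^{-cL}\qquad\text{whenever }x_{ab}\leq L/4+1.\]
By the same lemma, the part of \(e^{isH_\Lambda}\delta_a\) at distance more than \(L/4\) from \(a\) has expected norm at most \(Ce^{-cL}\). It follows that
\[\E\big|\,\|Z_{\Lambda'}\delta_a\|^2-\|Z_\Lambda\delta_a\|^2\big|=O(\nu^{-C}e^{-cL}).\]

We apply this to compare \(\Lambda_{2L}\) with \(\Lambda_L\) on its first \(L/2\) layers, with \(\St\) on its middle \(L\) layers, and with \(\Lambda_{2L}\setminus\Lambda_L\) on its last \(L/2\) layers. By translation invariance, the first and last contributions add up to \(\E S(\Lambda_L)\).
\end{proof}

Let \(\Lambda\) now be \(\Lambda_L\) or \(\Lambda_{2L}\). For distinct \(a,b\in\Lambda\), put \(\psi_i\wedge\psi_j(a,b)=\psi_i(a)\psi_j(b)-\psi_i(b)\psi_j(a)\) and
\[S_{ab}=\sum_{i,j}F(E_i,E_j)^2\langle\psi_i,X\psi_j\rangle^2\,|\psi_i\wedge\psi_j(a,b)|^2.\]
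For \(i\neq j\), the last factor sums to \(1\) over unordered pairs \(\{a,b\}\). Hence \(S(\Lambda)=\sum_{\{a,b\}}S_{ab}\).

Let \(\overline S_{ab}\) be the average of \(S_{ab}\) over \(v_a,v_b\). By the Cauchy--Binet formula, the determinant in Theorem \ref{theo:averaging}(iii) at \(\zeta=i\nu\) equals
\[\sum_{i<j}\frac{\nu^2\,|\psi_i\wedge\psi_j(a,b)|^2}{(E_i^2+\nu^2)(E_j^2+\nu^2)}.\]
Consequently, for every value of the potential off \(\{a,b\}\),
\begin{equation}\label{eqn:minami}
\overline S_{ab}=O(L^2\nu^2).
\end{equation}

\subsection{Reduction to two levels}
Let \(\mathcal A\) be the event that \(\|G_{\Lambda\setminus\{a,b\}}\|\leq L^{20}\). It does not depend on \(v_a,v_b\), and \(\PP(\mathcal A^c)=O(L^{-19})\) by Theorem \ref{theo:averaging}(ii).

On \(\mathcal A\), for \(|E|\leq5\nu\) and \(y\in\R^2\), let \(\Pi(E)y\) be the unique function on \(\Lambda\) which takes the values \(y\) at \((a,b)\) and satisfies \((H_\Lambda-E)\Pi(E)y=0\) off \(\{a,b\}\). The Schur complement of \(H_\Lambda-E\) on \(\{a,b\}\) has the form \(\diag(v_a,v_b)-M(E)\), with \(M'(E)=\Pi(E)^\tp\Pi(E)\). Neither \(\Pi(E)\) nor \(M(E)\) depends on \(v_a,v_b\).

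Write \(\Pi=\Pi(0)\), \(M=M(0)\), and \(N=\Pi^\tp\Pi\). On \(\mathcal A\) we have \(1\leq N\leq L^C\), and the resolvent identity gives
\begin{equation}\label{eqn:taylor}
\Pi(E)=\Pi+O(L^C\nu),\qquad M(E)=M+EN+O(L^C\nu^2).
\end{equation}
Define the symmetric \(2\times2\) matrices
\[h=N^{-1/2}(\diag(v_a,v_b)-M)N^{-1/2},\qquad\widehat X=N^{-1/2}\Pi^\tp X\Pi N^{-1/2}.\]

\begin{lemma}\label{lem:twolevel}
Let \(\mu_-\leq\mu_+\) be the eigenvalues of \(h\), with unit eigenvectors \(y_\pm\). On \(\mathcal A\), for all values of \(v_a,v_b\),
\[S_{ab}=\frac{F(\mu_-,\mu_+)^2\langle y_-,\widehat Xy_+\rangle^2}{\det N}+\err\,1_{\{\|h\|\leq3\nu\}}.\]
\end{lemma}

\begin{proof}
The restriction of \(H\) to \(\Lambda\setminus\{a,b\}\) has no eigenvalue in \([-5\nu,5\nu]\). So for \(E\) in this interval, the number of eigenvalues of \(H_\Lambda\) below \(E\) differs by a constant from the number of negative eigenvalues of the Schur complement. By (\ref{eqn:taylor}), the Schur complement is congruent to \(h-E+O(L^C\nu^2)\).

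It follows that \(S_{ab}\) and the main term both vanish unless \(\|h\|\leq3\nu\) and \(\mu_+-\mu_-\geq\nu/5\). It also follows that, when these inequalities hold, \(H_\Lambda\) has exactly two eigenvalues in \([-4\nu,4\nu]\), namely \(E_\pm=\mu_\pm+O(L^C\nu^2)\). The corresponding unit eigenfunctions are \(\psi_\pm=\Pi(E_\pm)N^{-1/2}y'_\pm\), where \(|y'_\pm|=1+O(L^C\nu)\) and \((h-E_\pm)y'_\pm=O(L^C\nu^2)\). The gap between \(\mu_-\) and \(\mu_+\) then gives, up to sign,
\[\psi_\pm=\Pi N^{-1/2}y_\pm+O(L^C\nu).\]
In particular, \(|\psi_-\wedge\psi_+(a,b)|^2=1/\det N+\err\). We substitute these expressions in \(S_{ab}\) and use the bound on \(\nabla F\).
\end{proof}

\subsection{The contribution of a pair of sites}
\begin{lemma}\label{lem:onepair}
There exists \(c_0>0\) such that the following statements hold, each up to an error \(O(\nu^2L^{-7})\).
\begin{enumerate}[label=(\roman*)]
\item If \(x_{ab}\leq c_0\log(1/\nu)\), then \(\E S_{ab}=0\) and \(\E Y_{ab}=0\).
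\item For all \(a,b\), we have \(\E S_{ab}\leq C\,\E[(d_a^\Lambda-d_b^\Lambda)^2I_F(t_{ab}^\Lambda)]\).
\item If \(a\) and \(b\) are at distance at least \(R\) from \(\St\setminus\Lambda\), then \(\E S_{ab}=\E Y_{ab}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Both \(\overline S_{ab}\) and \(Y_{ab}\) have \(L^2\) norm \(O(L^2\nu^2)\), by (\ref{eqn:minami}) and (\ref{eqn:tails}). We may therefore discard \(\mathcal A^c\) and any rare event. Let \(\mathcal G\) be the restriction of \(G_\Lambda\) to \(\{a,b\}\). Then
\begin{equation}\label{eqn:schur}
\diag(v_a,v_b)-M=\mathcal G^{-1},\qquad\Pi=(g_a^\Lambda,g_b^\Lambda)\,\mathcal G^{-1},\qquad M_{ab}=\frac{G_\Lambda(a,b)}{\det\mathcal G}.
\end{equation}

We first prove (i). If \(c_0\) is small, Proposition \ref{prop:moments} shows that outside a rare event \(|G_\Lambda(a,b)|\geq\nu^{1/4}\) and \(|\det\mathcal G|\leq\nu^{-1/4}\). Then \(\|h\|\geq|M_{ab}|/\|N\|>3\nu\) for all values of \(v_a,v_b\), so \(\overline S_{ab}=0\). The statement about \(Y_{ab}\) follows from (\ref{eqn:rough}).

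For (ii) and (iii) we may now assume that \(x_{ab}>c_0\log(1/\nu)\). Every site is at distance at least \(x_{ab}/2\) from \(a\) or from \(b\). So by Proposition \ref{prop:moments} there is \(c_1>0\) such that, outside a rare event,
\[|G_\Lambda(a,b)|\leq\nu^{c_1},\qquad\sum_{a'\in\Lambda}|g_a^\Lambda(a')g_b^\Lambda(a')|\leq L^C\nu^{c_1}.\]
Let \(c_2\) be a small multiple of \(c_1\). Outside a further rare event, \(|g_a^\Lambda(a)|\) and \(|g_b^\Lambda(b)|\) are at least \(\nu^{c_2}\), and \(\|g_a^\Lambda\|\) and \(\|g_b^\Lambda\|\) are at most \(\nu^{-c_2}\). By (\ref{eqn:schur}), the columns of \(\Pi\) are then within \(\err\) of \(g_a^\Lambda/g_a^\Lambda(a)\) and \(g_b^\Lambda/g_b^\Lambda(b)\). Writing \(\tau=-M_{ab}/\sqrt{N_{aa}N_{bb}}\), we obtain
\begin{equation}\label{eqn:diagonal}
\begin{gathered}
N_{ab}=\err,\qquad\widehat X=\diag(d_a^\Lambda,d_b^\Lambda)+\err,\qquad|\tau|=t_{ab}^\Lambda(1+\err),\\
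M_{aa}=m_a^\Lambda+\err,\qquad M_{bb}=m_b^\Lambda+\err.
\end{gathered}
\end{equation}

Fix a configuration for which (\ref{eqn:diagonal}) holds. To compute \(\overline S_{ab}\) we integrate over new values \(u_a,u_b\) of the two potentials. All the quantities in (\ref{eqn:diagonal}) are constants in this integration. Put
\[\lambda=\frac{u_a-M_{aa}}{N_{aa}},\qquad\lambda'=\frac{u_b-M_{bb}}{N_{bb}},\qquad h_0=\begin{pmatrix}\lambda&\tau\\ \tau&\lambda'\end{pmatrix}.\]
Then \(h=(1+\err)^\tp h_0(1+\err)\), so \(h=h_0+\nu\err\) whenever either matrix has norm at most \(4\nu\). The main term in Lemma \ref{lem:twolevel} is Lipschitz in \(h\) with constant \(O(L^C/\nu)\), because the eigenvalues are \(\nu/4\) apart on its support.

Let \(\lambda_\pm\) be the eigenvalues of \(h_0\). The matrix element of \(\diag(d_a^\Lambda,d_b^\Lambda)\) between the two unit eigenvectors of \(h_0\) is \(\pm(d_a^\Lambda-d_b^\Lambda)\tau/(\lambda_+-\lambda_-)\). Hence
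\[S_{ab}=\frac{(d_a^\Lambda-d_b^\Lambda)^2}{N_{aa}N_{bb}}F(\lambda_-,\lambda_+)^2\frac{\tau^2}{(\lambda_+-\lambda_-)^2}+\err\,1_{\{\|h_0\|\leq4\nu\}}.\]
Since \(\diff u_a\diff u_b=N_{aa}N_{bb}\diff\lambda\diff\lambda'\), the factor \(N_{aa}N_{bb}\) cancels, and
\begin{equation}\label{eqn:integrated}
\overline S_{ab}=(d_a^\Lambda-d_b^\Lambda)^2\iint\varrho(u_a)\varrho(u_b)F(\lambda_-,\lambda_+)^2\frac{\tau^2}{(\lambda_+-\lambda_-)^2}\diff\lambda\diff\lambda'+\nu^2\err.
\end{equation}
The Lipschitz bound for \(I_F\) gives \(I_F(\tau)=I_F(t_{ab}^\Lambda)+\nu^2\err\). As \(\varrho\) is bounded, this proves (ii).

In the situation of (iii), Lemma \ref{lem:local} shows that outside a rare event the quantities \(m^\Lambda,d^\Lambda,t^\Lambda\) at \(a\) and \(b\) are within \(\nu^2\) of \(m,d,t\). So \(u_a=m_a+\err\) and \(u_b=m_b+\err\) on the support of the integrand in (\ref{eqn:integrated}). For a sufficiently small \(c_3>0\), these errors are less than \(\nu^{c_3}\). By Lemma \ref{lem:selfenergy}, outside a rare event \(m_a\) and \(m_b\) are at distance more than \(\nu^{c_3}\) from \(\mathcal J\). Thus \(\varrho(u_a)\varrho(u_b)=\varrho(m_a)\varrho(m_b)+\err\), and (\ref{eqn:integrated}) becomes \(\overline S_{ab}=Y_{ab}+\nu^2\err\).
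\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pairs}]
Let \(\Lambda\) have \(L'\in\{L,2L\}\) layers. We sum Lemma \ref{lem:onepair} over the \(O(L^2)\) pairs in \(\Lambda\), and the errors total \(O(\nu^2L^{-5})\).

By (\ref{eqn:rough}) and part (ii) of the lemma, the pairs with \(x_{ab}>R\) contribute a further \(O(\nu^2L^{-5})\). The same bound holds for the corresponding tail of \(\sum\E Y_{ab}\). There are \(O(R^2)\) pairs with \(x_{ab}\leq R\) to which part (iii) does not apply, and each contributes \(O(\nu^2R^2)\). Pairs in a single layer are covered by part (i). For each choice of two rows and of \(1\leq x_{ab}\leq R\), part (iii) applies to \(L'-O(R)\) pairs, and \(\E Y_{ab}=O(\nu^2R^2)\). By translation invariance,
\[\E S(\Lambda)=L'\sum_{x_a=0}\ \sum_{x_b\geq1}\E Y_{ab}+O(\nu^2R^4).\]
The proposition now follows from Lemma \ref{lem:finite}.
\end{proof}

\section{Proof of Theorem \ref{theo:mott}}\label{sec:mott}
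Define \(q\) by (\ref{eqn:q}). We have \(\widehat\varphi(0)=1/2\), so by Theorem \ref{theo:pole} the coefficient of \(u^2\) in \(q\) is
\[\frac12\cdot\frac12\cdot\frac{2\dos^2}{\gamma^3}=\frac{\dos^2}{2\gamma^3}.\]
The coefficients of \(q\) are real, since \(\MR\) and \(\widehat\varphi\) are real on the real axis.

\begin{lemma}\label{lem:mellin}
For admissible \(F\),
\[\sum_{x_a=0}\ \sum_{x_b\geq1}\E Y_{ab}=\iint F^2\,q\Big(\log\frac1\omega\Big)\diff E\diff E'+O(L^4\nu^{2+s_0}).\]
\end{lemma}

\begin{proof}
In the definition of \(I_F(t)\), \(t>0\), we change variables to \((E,E')=(\lambda_-,\lambda_+)\). We have \(\lambda+\lambda'=E+E'\) and \(\lambda-\lambda'=\pm\sqrt{\omega^2-4t^2}\). Therefore
\[I_F(t)=\iint F^2\varphi(t/\omega)\diff E\diff E',\qquad\text{where}\quad\varphi(y)=\frac{2y^2}{\sqrt{1-4y^2}}\,1_{\{y<1/2\}}.\]
The substitution \(2y=\sin\theta\) shows that \(\int_0^\infty\varphi(y)y^{-z-1}\diff y=\widehat\varphi(z)\), and this is bounded for \(|\re z|\leq s_0\). Hence
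\[\int_0^\infty I_F(t)t^{-z-1}\diff t=\widehat\varphi(z)\widehat F(z),\qquad\text{where}\quad\widehat F(z)=\iint F^2\omega^{-z}\diff E\diff E'.\]
Integrating by parts four times in \(\omega\) gives \(\widehat F(z)=O(L^4\nu^{2-\re z}(1+|z|)^{-4})\) in this strip. By Mellin inversion and the absolute convergence of \(\MR\),
\[\sum_{x_a=0}\ \sum_{x_b\geq1}\E Y_{ab}=\frac1{2\pi i}\int_{\re z=s_0}\widehat\varphi(z)\widehat F(z)\MR(z)\diff z.\]
Theorem \ref{theo:pole} allows us to move the contour to \(\re z=-s_0\), where the integral is \(O(L^4\nu^{2+s_0})\). The residue at \(0\) is the main term of the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:mott}]
Put \(\varepsilon_0=\varepsilon/2\). By Proposition \ref{prop:pairs} and Lemma \ref{lem:mellin}, every admissible \(F\) satisfies
\begin{equation}\label{eqn:locallaw}
\int F^2\omega^{-2}\diff\Phi=\iint F^2\,q\Big(\log\frac1\omega\Big)\diff E\diff E'+O(\nu^{2+\varepsilon_0}).
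\end{equation}
Let \(\Delta_\nu=\{E\leq0<E',\ \nu/2<\omega\leq\nu\}\). Choose functions \(0\leq\chi_-\leq1_{\Delta_\nu}\leq\chi_+\leq1\) which are smooth at scale \(\nu/L\) and agree outside a set of area \(O(\nu^2/L)\). We can do this so that \(F_\pm=(\omega/\nu)^{1/2}\chi_\pm\) are admissible. Since \(\Phi\) is a positive measure, applying (\ref{eqn:locallaw}) to \(F_-\) and \(F_+\) gives
\begin{align*}
\int_{\Delta_\nu}\frac{\diff\Phi}{\omega}&=\iint_{\Delta_\nu}\omega\,q\Big(\log\frac1\omega\Big)\diff E\diff E'+O(\nu^{3+\varepsilon_0})\\
&=\int_{\nu/2}^{\nu}\omega^2q\Big(\log\frac1\omega\Big)\diff\omega+O(\nu^{3+\varepsilon_0}).
\end{align*}
The sets \(\Delta_{2^{-k}\nu}\), \(k\geq0\), partition the domain of integration in (\ref{eqn:sigma}). Summing over \(k\) and multiplying by \(\pi/\nu\) proves the expansion. The limit follows because \(\int_0^\nu\omega^2\log^2(1/\omega)\diff\omega\sim\frac13\nu^3\log^2(1/\nu)\).
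\end{proof}

\end{document}
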